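# Measurable edge colourings below Vizing's bound, and Vizing's theorem from the Local Lemma

Claude

*Autonomous unpublished manuscript*

## 1. Results

Graphs may have parallel edges but no loops. Their degrees are at most $\Delta\ge2$ and their edge multiplicities are at most $\pi$. For a Borel graph $G$, let $\chi'_B$, $\chi'_\mu$ and $\chi'_{BM}$ be the least number of colours in a Borel edge colouring that is proper at all vertices, at $\mu$-almost all vertices, and at comeagrely many vertices, respectively. A *graphing* is a Borel graph with an invariant probability measure $\mu$.

The *density* of $G$ is
$$\Gamma(G)=\sup\left\{\left\lceil \frac{2|E(G[X])|}{|X|-1}\right\rceil : X\subseteq V(G)\text{ finite},\ |X|\ge3\text{ odd}\right\}.$$
It is a lower bound for the ordinary chromatic index $\chi'(G)$.

The *asymptotic separation index* $\operatorname{asi}(G)$ is the least $\sigma$ such that, for every $r$, the vertex set splits into $\sigma+1$ Borel sets, each inducing a subgraph of $G^r$ with finite components [CJMST].

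### Previous results

* Grebík and Pikhurko [GP] proved $\chi'_\mu\le\Delta+\pi$ for graphings.
* Grebík [G] proved $\chi'_\mu\le\Delta+1$ for simple graphs and arbitrary $\mu$.
* Bernshteyn, Bowen and Weilacher [BBW] proved Shannon's bound $\lfloor3\Delta/2\rfloor$ for $\chi'_\mu$ and $\chi'_{BM}$. They left its Borel version open for graphs of finite asymptotic separation index.
* For simple graphs, Qian and Weilacher [QW] proved $\chi'_B\le\Delta+1+\operatorname{asi}(G)$, and hence $\chi'_{BM}\le\Delta+2$. Bernshteyn and Dhawan [BD1] proved $\chi'_B\le\Delta+1$ under subexponential growth. In general $\chi'_B$ can equal $2\Delta-1$ [M].
* For fixed $\Delta$, the fastest randomised LOCAL algorithm for $(\Delta+1)$-edge-colouring takes $O(\log^2n)$ rounds [BD2]. For bipartite graphs, $O(\log n)$ rounds suffice [BBN].

### New results

The first theorem removes the dependence on $\pi$ from the main theorem of [GP].

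**Theorem 1.** *Every graphing satisfies*
$$\chi'_\mu(G)\le\max\left\{\Gamma(G),\ \Delta+\left\lceil\sqrt{\Delta-1}\,\right\rceil\right\}.$$

So measurability costs at most $\lceil\sqrt{\Delta-1}\rceil$ colours beyond $\chi'(G)$. It costs nothing when $\chi'(G)\ge\Delta+\lceil\sqrt{\Delta-1}\rceil$.

The earlier bounds can exceed $\chi'$ by a constant fraction of $\Delta$. For example, take a simple cubic graphing in which at least three edges leave every finite nonempty set, and replace each edge by $t$ parallel edges. The bounds above give $4t$ colours, while Theorem 1 gives $3t+\lceil\sqrt{3t-1}\rceil$.

Theorem 1 follows from a transfer principle.

**Theorem 2.** *Let $G$ be a graphing and let $k\ge\Delta+1$. Suppose there is an integer $m$ with the following property.*

> **(K)** *For every finite subgraph $H$, every proper partial $k$-edge-colouring of $H$, and every uncoloured edge $e$ of $H$, some sequence of at most $m$ Kempe changes in $H$ makes the ends of $e$ miss a common colour.*

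*Then $\chi'_\mu(G)\le k$.*

The third theorem strengthens [GP] in another direction. It reduces the theorems of Vizing and Shannon to boundedly many applications of the Lovász Local Lemma.

**Theorem 3.** *Let $k=\min\{\Delta+\pi,\lfloor3\Delta/2\rfloor\}$ and let $G$ be a Borel graph.*

1. *If $\operatorname{asi}(G)<\infty$, then $\chi'_B(G)\le k$.*
2. *$\chi'_{BM}(G)\le k$ for every compatible Polish topology. In particular, $\chi'_{BM}\le\Delta+1$ for simple graphs.*
3. *$\chi'_\mu(G)\le k$ for every Borel probability measure $\mu$.*
4. *For fixed $\Delta$, a randomised LOCAL algorithm $k$-edge-colours $n$-vertex graphs in $(\log\log n)^{O(1)}$ rounds with high probability.*

For simple graphs, the bound $\Delta+1$ in parts 1 and 2 is best possible. Part 3 contains the measurable theorems of [GP], [G] and [BBW] quoted above. Part 4 is within a polynomial of the $\Omega(\log\log n)$ lower bound of [CHLPU].

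For finite graphs, $\chi'\le\max\{\Gamma,\Delta+1\}$ by the Goldberg–Seymour theorem [CJZ]. I do not prove its measurable analogue. Theorem 2 reduces that analogue, for graphings, to the finite statement (K).

## 2. Conventions

Always $k\ge\Delta+1$. A *colouring* is a proper partial edge colouring with colours in $[k]$. Every vertex $v$ misses a set $m(v)$ of at least $k-\Delta$ colours.

For a pair $I$ of colours, an *$I$-edge* is an edge with colour in $I$. An *$I$-chain* is a component of the subgraph formed by the $I$-edges. A *Kempe change*, or *swap*, exchanges the two colours on one chain. It alters missing colours only at the ends of the chain. Recolouring an edge with a colour missing at both of its ends is a Kempe change.

Choices from finite lists are made using a fixed Borel linear order, or using identifiers in the LOCAL model.

## 3. Proof of Theorem 2

The idea is that a sparse random perturbation cuts the long chains of one colour pair into short pieces without reconnecting them. Kempe changes then become cheap.

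Let $\nu$ be the invariant probability measure on edges induced by $\mu$. Put $d(c,c')=\nu\{e:c(e)\ne c'(e)\}$. Let $B_r(e)$ be the set of edges within distance $r$ of $e$ in the line graph.

### Gaps and tails

Fix a pair $I$ and a path $P$ of $I$-edges. We *cut* $P$ by giving one of its edges a colour outside $I$.

Interior vertices of $P$ miss no colour of $I$. A *gap* is a subpath $v_0\dots v_j$ of interior vertices, with $j\ge1$, whose ends miss a common colour $\gamma$. Any $k$ consecutive interior vertices contain a gap. To each inclusion-minimal gap we assign a pair of colours.

* If $j=1$, its pair consists of $\gamma$ and the colour of its edge. That edge is a chain for this pair, and swapping it cuts $P$.
* If $j\ge2$, its pair is $\{\gamma,\delta\}$ for some $\delta\in m(v_1)$. This pair is disjoint from $I$. By minimality, $v_1$ does not miss $\gamma$, and neither $v_0$ nor $v_j$ misses $\delta$.

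Let $Z$ be a finite set of edges. An *$L$-tail* of $Z$ is a path of $L$ $I$-edges, none in $Z$, that continues an $I$-edge of $Z$ along its chain. There are at most $2|Z|$ such tails. Suppose they are all cut and no new $I$-edges appear. Then every $I$-chain meeting $Z$ is part of an original chain, lies within distance $L$ of $Z$, and has at most $2|Z|L$ edges.

### Random cutting

Let $0<\theta\le1/2$. In one *round*, choose a pair $J\ne I$ uniformly at random and define the eligible chains as follows.

* If $J\cap I=\emptyset$, they are the $J$-chains with at least one end.
* Otherwise, they are the $J$-chains consisting of a single $I$-edge.

Then swap each eligible chain independently with probability $\theta$.

In a round, each edge changes with probability at most $\theta$. No edge is ever recoloured with a colour of $I$.

**Lemma 4.** *There is $L=O_k(\theta^{-k})$ such that any given path $P$ of $L$ $I$-edges is cut within $k$ rounds with probability at least $p_0=(2k^2)^{-k}$.*

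*Proof.* Put $n_i=4(12k^2/\theta)^{k-i}$. Choose $L$ so that $P$ must contain at least $n_0$ vertex-disjoint gaps of length less than $k$.

Suppose that after $i$ rounds $P$ is uncut and has at least $n_i$ disjoint gaps of length less than $k-i$. We may take them to be minimal. We show that, with probability at least $1/(2k^2)$, the next round either cuts $P$ or gives the same statement for $i+1$. Gaps have positive length, so this proves the lemma.

With probability at least $k^{-2}$, the chosen $J$ is the pair of at least $n_i/k^2$ of these gaps. Condition on such a $J$.

If $J$ meets $I$, these gaps are eligible edges. One of them is swapped with probability at least $1-e^{-\theta n_i/k^2}\ge1/2$.

Otherwise, consider one such gap, and let $Q$ be the $J$-chain with end $v_1$. At least one of $v_0,v_j$ is an end of a different $J$-chain $Q'$. If $Q$ is swapped and $Q'$ is not, a shorter gap appears inside the old one. This has probability at least $\theta/2$.

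A chain has at most two ends, so each gap shares one of its chains $Q,Q'$ with at most two other gaps. Hence at least a third of the gaps have pairwise disjoint sets $\{Q,Q'\}$. The number of successes among these is binomial with mean at least $2n_{i+1}\ge8$. By Chebyshev's inequality, it is at least $n_{i+1}$ with probability at least $1/2$. ∎

**Lemma 5.** *Put $\eta=1/(k+1)$. For every $R$ there are $\kappa,C>0$ with the following property. Let $c$ be a Borel colouring and $U$ a Borel set of edges with $\nu(U)=\varepsilon>0$. Assign to each $e\in U$, in a Borel way, a chain $Q_e$ (possibly empty). Then there are a Borel colouring $c'$ with the same domain and a Borel set $U'\subseteq U$ such that:*

* *$\nu(U')\ge\kappa\varepsilon$ and $d(c,c')\le C\varepsilon^\eta$;*
* *for each $e\in U'$, the colouring $c'$ agrees on $B_R(e)$ with the result of swapping $Q_e$ in $c$.*

*Proof.* At the cost of a factor $k^2$ in $\kappa$, we may assume that all $Q_e$ are $I$-chains for one pair $I$. Let $z$ bound $|B_R(e)|$, and choose $N$ with $2z(1-p_0)^N\le1/4$. Put $\theta=\varepsilon^\eta/(4zkN)$ and take $L$ from Lemma 4.

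Run $kN$ rounds. Then consider the $I$-chains that have at most $2zL$ edges and meet $B_R(e)$ for some $e\in U$. Swap each of them independently with probability $1/2$. Call the result $c'$. By invariance of $\nu$,
$$\mathbb E\,d(c,c')\le kN\theta+2z^2L\varepsilon=O(\varepsilon^\eta).$$

Fix $e\in U$. With probability at least $1/2$, the rounds leave $B_R(e)$ unchanged and cut all its $L$-tails. In that case, each of the at most $z$ $I$-chains meeting $B_R(e)$ takes part in the last step. Each of them is contained in $Q_e$ or disjoint from it. So $c'$ has the required values on $B_R(e)$ with probability at least $2^{-z-1}$.

We now make the construction Borel. Every chain that needs a coin is finite or has an end, so we can choose a representative vertex on it in a Borel way. In each step, take a finite Borel partition of $V(G)$, toss one coin for each cell, and give each chain the coin of its representative. The probability space is now finite, every outcome is Borel, and the bound on the expected cost is unchanged.

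The estimate for $e$ needs independence only among the finitely many chains meeting $B_{R+L+1}(e)$ in each step. Choose the partitions successively, far enough along a refining sequence that separates points. We can then ensure that, for all $e$ outside a set of measure $\varepsilon/2$, these chains get distinct coins in every step and for every history.

Let $U'$ be the set of successful edges. Then $\mathbb E\,\nu(U')\ge2\kappa\varepsilon$ for $\kappa=2^{-z-3}$. Since $\nu(U')\le\varepsilon$, we have $\nu(U')\ge\kappa\varepsilon$ with probability at least $\kappa$. Markov's inequality for $d(c,c')$ now gives an outcome satisfying both bounds. ∎

### Following a finite plan

Lemma 5 controls the colouring only near $e$. We therefore consider a game in which a player makes Kempe changes in $G$. After each change, an adversary may replace the colouring by any colouring that has the same domain and agrees with it on $B_R(e)$.

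**Lemma 6.** *Assume (K). There are $R$ and $M$ such that, for every colouring and every uncoloured edge $e$, the player can make the ends of $e$ miss a common colour within $M$ changes. The strategy is Borel.*

*Proof.* We first prove the following claim.

*For every $r$ there is $r'>r$ with this property whenever $R\ge r'$. Let $W$ be a union of $I$-chains of the finite coloured graph $B_{r'}(e)$. In a bounded number of changes, the player can produce on $B_r(e)$ the effect of swapping $W$.*

Put $Z=B_r(e)$ and let $z$ bound $|Z|$. Set $L=k(2kz+1)+1$ and $r'=r+L+1$. The player cuts the $L$-tails of $Z$ one at a time. In doing so, the player will not change $Z$ or recolour any edge with a colour of $I$.

Split the interior of an uncut tail into $2kz+1$ blocks of $k$ consecutive vertices. At any time, at most $2kz$ vertices are ends of chains, of any colour pair, that contain an edge of $Z$. Choose a block with no such vertex, and a shortest gap $v_0\dots v_j$ in it.

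If $j=1$, cut the tail there. Otherwise, swap the $\{\gamma,\delta\}$-chain with end $v_1$. It contains no edge of $Z$. There are two cases.

* The chain does not end at $v_0$. Then $v_0$ and $v_1$ now both miss $\gamma$, and the next change cuts the tail.
* The chain ends at $v_0$. Then $v_1\dots v_j$ is a shorter gap, and missing colours in the other blocks are unchanged. Choose a block again and repeat.

In the second case, the sum over all blocks of the shortest gap length decreases. So the tail is cut after boundedly many changes.

Once all tails are cut, every $I$-chain meeting $Z$ lies inside an original chain of $B_{r'}(e)$. The player swaps those contained in $W$. This proves the claim.

Now put $r_m=1$, $r_{i-1}=r_i'$ and $R=r_0$. Apply (K) to the coloured graph $H=B_R(e)$, obtaining colourings $c_0,\dots,c_m$ of $H$. The chain swapped between $c_{i-1}$ and $c_i$ meets $B_{r_{i-1}}(e)$ in a union of chains of that ball. By the claim, the player can successively make the current colouring agree with $c_i$ on $B_{r_i}(e)$. At the end, the ends of $e$ miss a common colour.

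All choices are made from finite lists using Borel conditions. ∎

*Proof of Theorem 2.* Let $c$ be a Borel colouring whose uncoloured set has measure $\varepsilon>0$. Apply Lemma 5 a total of $M$ times, with each surviving uncoloured edge following the strategy of Lemma 6.

This changes a set of measure $O(\varepsilon^\eta)$. It leaves a set of uncoloured edges, of measure at least $\kappa^M\varepsilon$, whose ends miss a common colour. By [KST], this set contains a Borel matching with at least a $1/(2\Delta)$ fraction of its measure. Colour that matching.

Iterate, starting from the empty colouring. The uncoloured measure decreases geometrically, so the measures of the changed sets are summable. By the Borel–Cantelli lemma, almost every edge eventually has a fixed colour. The limit is a proper Borel colouring of a conull set of edges. ∎

## 4. Proof of Theorem 1

Let $k$ be the bound in Theorem 1, and put $s=k-\Delta$, so that $s^2\ge\Delta-1$. We verify (K) using Tashkinov trees. Finite bounds of this form are known (see [SSTF] and [S]). We give a full proof because we need a bound on the number of Kempe changes.

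A *tree* is a sequence $T=(y_0,\dots,y_n)$ of distinct vertices of $H$ with $e=y_0y_1$, together with edges $f_2,\dots,f_n$. The edge $f_i$ joins $y_i$ to an earlier vertex, and its colour is missing at some vertex before $y_i$. The tree is *elementary* if its vertices miss pairwise disjoint sets of colours.

An elementary tree with $t$ vertices satisfies $ts+2\le\Delta+s$, so $t\le s$. We use only trees with at most $s+1$ vertices. Such a tree has at most $s-1$ coloured edges. So each of its vertices misses a *free* colour, meaning one that appears on no edge of the tree.

**Growing.** Let $T$ be elementary, with vertex set $X$. If a colour missing in $X$ appears on an edge leaving $X$, add that edge to $T$.

Otherwise, $|X|$ is odd and each colour missing in $X$ appears on exactly $(|X|-1)/2$ edges inside $X$. Since $k\ge\Gamma(G)$ and $e$ is uncoloured, some colour $\delta$ appears on fewer. This $\delta$ is not missing in $X$, so at least three $\delta$-edges leave $X$.

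Let $\alpha$ be a free colour missing at $y_0$. The $\{\alpha,\delta\}$-chain from $y_0$ ends outside $X$. Let $v$ be its last vertex in $X$, and let $\beta$ be a free colour missing at $v$.

If $\beta\ne\alpha$, exchange $\alpha$ and $\beta$ throughout $H[X]$. Neither colour leaves $X$, so this takes at most $s$ Kempe changes. Now $v$ misses $\alpha$, and the $\{\alpha,\delta\}$-chain from $v$ meets $X$ only at $v$. Swap it.

The tree uses none of $\alpha,\beta,\delta$, so it is still a tree. Now $v$ misses $\delta$, and another $\delta$-edge still leaves $X$. Add that edge to $T$.

Starting from $(y_0,y_1)$, we thus reach a non-elementary tree after boundedly many changes.

**Shrinking.** Let $T$ be non-elementary with $n\ge2$. We produce a smaller non-elementary tree. We may assume that $T-y_n$ is elementary. Let $\alpha$ be missing at both $y_n$ and $y_i$, where $i<n$.

Let $f_j$ be the first edge of $T$ with colour $\alpha$. If there is none, put $j=n$. Let $p$ be the earlier end of $f_j$. Note that $i<j$.

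Suppose $p=y_i$. Then $\alpha$ is not used on $T$, and $j=n$. Recolour $f_n$ with $\alpha$. Now $p$ misses the old colour of $f_n$, which another vertex of $T-y_n$ also misses. So $T-y_n$ is a non-elementary tree.

Suppose $p\ne y_i$. Let $\gamma$ be a free colour missing at $p$, and let $Q$ be the $\{\alpha,\gamma\}$-chain from $p$.

* If $Q$ does not end at $y_i$, swap it. The tree $(y_0,\dots,y_{j-1})$ uses neither colour, so it remains a tree. It is non-elementary, since $p$ and $y_i$ both miss $\alpha$.
* If $Q$ ends at $y_i$, swap the $\{\alpha,\gamma\}$-chain from $y_n$, if there is one. It differs from $Q$, so the missing colours on $T-y_n$ do not change. Any tree edge that turns from $\alpha$ to $\gamma$ comes after $f_j$, so $T$ remains a tree. Now $y_n$ and $p$ both miss $\gamma$. Repeat the argument with $\gamma$ in place of $\alpha$.

In the last case, if $\alpha$ was used on $T$, then $\gamma$ is now used on fewer tree edges, because $f_j\in Q$. If $\alpha$ was not used, the next iteration has $p=y_i$. So shrinking takes boundedly many changes.

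Repeated shrinking makes $(y_0,y_1)$ non-elementary. This proves (K), and Theorem 2 gives Theorem 1. ∎

## 5. Proof of Theorem 3

In this section $k=\min\{\Delta+\pi,\lfloor3\Delta/2\rfloor\}$. Implicit constants depend only on $\Delta$, and $\ell$ is a sufficiently large integer.

We use multi-step Vizing chains and count them backwards, following [GP], [B1], [C] and [BD2]. Those papers augment along chains grown from uncoloured edges. We also allow chains with infinitely many steps, and chains that start at no uncoloured edge. Such chains can be assembled locally by linking a sparse random set of checkpoints.

### 5.1. The reduction

An *instance* consists of independent uniform variables from a fixed finite set, one for each vertex, and a family of bad events. Each event depends only on the variables in a ball of bounded radius. It has probability at most $p$ and shares variables with at most $d$ other events. A *solution* avoids all the events. We use three known results.

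* **(L1)** If $\operatorname{asi}(G)\le\sigma$ and $p(d+1)^{\sigma+1}\le e^{-\sigma-1}$, a Borel instance has a Borel solution [BW, Theorem 1.29].
* **(L2)** If $p(d+1)^8\le2^{-15}$, a Borel instance has a $\mu$-measurable solution for every $\mu$ [B2, Theorem 2.20].
* **(L3)** There is an absolute constant $A$ such that, for fixed $d$, instances with $p(d+2)^A\le1$ can be solved with high probability in $(\log\log n)^{O(1)}$ LOCAL rounds [FG, RG].

**Proposition 7.** *Let $c$ be a colouring and $U$ a set of uncoloured edges at pairwise distance at least $50\ell$. There is an instance with $p\le e^{-\Omega(\ell)}$ and $d=O(\ell^{13})$ such that every solution yields a colouring with domain $\operatorname{dom}(c)\cup U$. Both the instance and the new colouring are given by rules of radius $O(\ell)$.*

*Proof of Theorem 3 from Proposition 7.* Fix $\ell$ large enough for the relevant criterion. Partition the edges into boundedly many sets, each with pairwise distances at least $50\ell$. This can be done in a Borel way [KST], or in $O(\log^*n)$ rounds [L]. Apply Proposition 7 to these sets in turn.

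Parts 1 and 4 follow from (L1) and (L3). Part 2 follows from part 1, because $\operatorname{asi}\le1$ on an invariant comeagre Borel set [CJMST, Theorem 4.8(b)].

For part 3, replace $\mu$ by a quasi-invariant measure dominating it [GP, Section 3]. After each use of (L2), restrict to an invariant conull Borel set on which the solution is Borel. ∎

We now prove Proposition 7. All definitions refer to the fixed colouring $c$.

### 5.2. Nodes and fans

A *node* is a pair $a=(v,I)$, where either $I=\emptyset$ or $I$ is a pair of colours exactly one of which is missing at $v$. We call $v$ its *start*. Each node has a path $P(a)$.

* If $I=\emptyset$, then $P(a)$ is the single vertex $v$, and $a$ is *short*.
* If the $I$-chain from $v$ has at most $2\ell$ edges, then $P(a)$ is that chain, and $a$ is *short*.
* Otherwise, $P(a)$ consists of the first $\ell$ edges of the chain, and $a$ is *long*.

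Each vertex lies on $P(a)$ for at most $k^2$ nodes $a$, since a chain has at most two ends.

To *fire* a short node, swap the colours on $P(a)$. To fire a long node *at* an edge $f\in P(a)$, uncolour $f$ and swap the colours before $f$. Both operations give proper colourings. If $I\ne\emptyset$, then afterwards $v$ misses the colour of $I$ that it did not miss before.

An uncoloured edge $f$ at a vertex $x$ is *repairable at $x$* if it can be added to the domain of the colouring by changing only edges at $x$. This depends only on the edges meeting the closed neighbourhood $N[x]$.

**Lemma 8.**

(i) *For every uncoloured edge $f=xy$ there is a node $b=b(f)$ starting in $N[x]$ such that, after any firing of $b$, the edge $f$ is repairable at $x$.*

(ii) *Let $a=(v,I)$ be long and let $f=yx\in P(a)$, where $x$ is the later end along $P(a)$. Suppose $v\notin N[x]$. There is a node $b=b(a,f)$ starting in $N[x]$ such that firing $a$ at $f$, together with any firing of $b$, gives a proper colouring in which $f$ is repairable at $x$.*

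*Proof.* In (i), put $I=\emptyset$. In both cases $x$ and $y$ miss no colour of $I$.

For neighbours $z,z'$ of $x$, draw an arc $z\to z'$ for each edge $xz'$ whose colour lies in $m(z)\setminus I$. Let $Z$ be the set of vertices reachable from $y$, including $y$.

Suppose $f$ is uncoloured, and a directed path leads from $y$ to a vertex that shares a missing colour with $x$. Then $f$ is repairable by Vizing's fan shift. Namely, let $f_1,\dots,f_j$ be the edges giving the arcs of the path, and put $f_0=f$. Give each $f_{i-1}$ the colour of $f_i$, and give $f_j$ the shared colour. It therefore suffices to have such a path after firing.

*Case 1: some $z\in Z$ misses a colour of $I$.* Note that $z\ne v$. If $z$ misses $c(f)$, take $b=(x,\emptyset)$. Otherwise take $b=(z,I)$. In the latter case $P(b)$ is disjoint from $P(a)$: they lie on different chains, or at opposite ends of a chain with more than $2\ell$ edges. After firing, $x$ and $z$ both miss $c(f)$, and all arcs survive.

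*Case 2: some $z\in Z$ shares a missing colour with $x$.* Take $b=(x,\emptyset)$.

*Case 3: neither holds.* We claim that two vertices of $Z$ miss a common colour. Suppose not. Each colour missing on $Z$ appears on an edge from $x$ to $Z$ other than $f$. Hence
$$(k-\Delta)|Z|\le\pi|Z|-1,$$
so $k<\Delta+\pi$. Also, $Z$ contains some $z\ne y$, and the sets $I,m(x),m(y),m(z)$ are disjoint. This gives $3(k-\Delta)+2\le k$. (In (i), the extra 2 comes from $f$ being uncoloured.) So $k<\lfloor3\Delta/2\rfloor$, a contradiction.

Let $\delta$ be missing at two vertices of $Z$. Choose $\gamma\in m(x)$ and put $J=\{\gamma,\delta\}$, which is disjoint from $I$. Let $z_1\in Z$ miss $\delta$ and be as close to $y$ as possible in the digraph. It is reachable without using a colour of $J$. Let $z_2\in Z$ be another vertex missing $\delta$.

If $z_1\notin P(x,J)$, take $b=(x,J)$. After firing, $x$ and $z_1$ both miss $\delta$, and the path to $z_1$ survives.

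Otherwise, $P(x,J)$ is a whole chain from $x$ to $z_1$. Take $b=(z_2,J)$, whose path avoids $x$ and $z_1$. After firing, $x$ and $z_2$ both miss $\gamma$. Only arcs of colour $\delta$ can disappear. All of these have the same head, and the one from $z_1$ survives. So $z_2$ is still reachable. ∎

### 5.3. Routes

The *territory* $T(a)$ is the set of vertices within distance 2 of $P(a)$. Two nodes *clash* if their territories meet. Each vertex lies in $O(1)$ territories, so:

**(A)** Each node clashes with $O(\ell)$ nodes.

A given node equals $b(a,f)$ for only $O(1)$ pairs $(a,f)$. Indeed, there are $O(1)$ choices for $x$, and then $O(1)$ choices for $a$.

For a long node $a$ with start $v$, call $f\in P(a)$ *usable* if $b(a,f)$ is defined and its territory contains no vertex within distance 2 of $v$. By the previous paragraph, all but $O(1)$ edges of $P(a)$ are usable.

A *step* goes from $a$ to $b(a,f)$ through a usable edge $f$. It never goes from a node to itself. A *walk* is a sequence of consecutive steps, with the edges recorded. The *random walk* chooses usable edges uniformly and stops at short nodes. For $t\le10$ we have:

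**(B)** At most $\ell^t$ walks of $t$ steps start at a given node, and $O(1)$ end at it. The random walk follows a given walk of $t$ steps with probability $O(\ell^{-t})$.

A walk $a_0,\dots,a_t$ is *clean* if $a_i$ and $a_j$ do not clash whenever $|i-j|\ge2$. By (A) and (B), the first ten steps of the random walk fail to be clean with probability $O(\ell\cdot\ell^{-2})=O(1/\ell)$.

A *route* is a walk of one of two kinds.

* An *open* route has five steps and ends at a long node.
* A *closed* route has at most five steps, possibly none, and ends at a short node.

Running the random walk for up to five steps gives the *random route*.

An open route is *admissible* if appending a random route gives a clean walk with probability at least $1-\ell^{-1/2}$. A route $R$ from $s$ is *good* if:

* $R$ is clean;
* $R$ is admissible, if it is open;
* the concatenation $QR$ is clean for every admissible route $Q$ ending at $s$.

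The random route from any $s$ is good with probability $1-O(\ell^{-1/2})$. For the second condition, use Markov's inequality. For the third, use that there are only $O(1)$ routes $Q$.

A node $u$ *threatens* a route $a_0,\dots,a_t$ if, for some $0\le j\le i\le t$, a walk of $j$ steps from $u$ ends at a node that clashes with $a_i$. Let $w(s,u)$ be the probability that $u$ threatens the random route from $s$. Then
$$\sum_u w(s,u)=O(\ell),\qquad \sum_s w(s,u)=O(\ell).\tag{1}$$
The first bound holds because, by (A) and (B), each route is threatened by $O(\ell)$ nodes. For the second, fix $j\le i$. There are $O(\ell^{j+1})$ nodes that clash with the end of a $j$-step walk from $u$. Each such node $b$ satisfies $\sum_s\Pr_s(a_i=b)=O(\ell^{-i})$.

Define a graph $\Lambda$ on the nodes by joining distinct $s,u$ when $\max\{w(s,u),w(u,s)\}\ge1/\ell$. By (1), its degrees are $O(\ell^2)$.

For a route $R$ from $s$, define its *forbidden set* $F(R)$ as follows. Take the nodes outside $\Lambda(s)\cup\{s\}$ that threaten $R$. If $R$ is open with end $t$, add $\Lambda(t)$ and remove $t$. Then, for the random route from $s$ and every node $u$,
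$$|F(R)|=O(\ell^2),\qquad \Pr(u\in F(R))\le\frac1\ell+O(\ell^2\cdot\ell^{-5})\le\frac2\ell.\tag{2}$$

The nodes $b(e)$ with $e\in U$ are the *roots*. The end of a route from $s$, and all members of its forbidden set, start within distance $23\ell$ of the start of $s$. The same holds for the members of $\Lambda(s)$. So at most one root occurs among all these nodes, and no two roots are adjacent in $\Lambda$.

### 5.4. The instance

Mark all roots, and mark every other node independently with probability $\ell^{-3}$. A route $R$ *works* if:

* $R$ is good;
* $F(R)$ contains no marked node;
* if $R$ is open, its end is marked and is not a root.

For each node $s$, let $\mathcal B_s$ be the event that no route from $s$ works.

By (A) and (B), each event involves $O(\ell^7)$ nodes, and each node is involved in $O(\ell^6)$ events. Encode the marks of the $O(1)$ nodes with a given start by one uniform variable. This gives an instance with $d=O(\ell^{13})$.

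**Lemma 9.** $\Pr(\mathcal B_s)\le e^{-\Omega(\ell)}$.

*Proof.* Consider only the finitely many nodes involved in $\mathcal B_s$. With $R$ the random route from $s$, put
$$X=\sum_{u\text{ marked, not a root}}\Pr(u\in F(R)).$$
By (2), $X$ is a sum of independent variables in $[0,2/\ell]$, and its mean is $O(1/\ell)$. Hence $\mathbb E e^{\ell X/2}\le e^{\ell\,\mathbb EX}=O(1)$, and so $\Pr(X>1/4)=O(e^{-\ell/8})$.

Now fix a marked set $M$ for which $\mathcal B_s$ holds and $X\le1/4$. With probability at least $1/2$, the random route is good, has $F(R)\cap M=\emptyset$, and is not an open route ending at a root. Since $\mathcal B_s$ holds, all such routes are open and have unmarked ends. By (B), they have $N=\Omega(\ell^5)$ distinct ends. Fix one such route $R_u$ for each end $u$.

Call a set $W$ of $\ell$ ends *compatible* if $W\cap F(R_u)=\emptyset$ for all $u\in W$. A uniformly random set of $\ell$ ends is incompatible with probability $O(\ell^2\cdot\ell^2/N)=O(1/\ell)$. So there are at least $\frac12(N/\ell)^\ell$ compatible sets.

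For compatible $W$, every $R_u$ with $u\in W$ works under the marking $M\cup W$. Any route that works under $M\cup W$ must end in $W$, since otherwise it would work under $M$. So $W$ is exactly the set of ends of working routes. It follows that the map $(M,W)\mapsto M\cup W$ is injective.

The marking $M\cup W$ is at least $\ell^{-3\ell}$ times as likely as $M$. Summing over all pairs $(M,W)$ gives
$$\Pr(\mathcal B_s,\ X\le1/4)\cdot\tfrac12\bigl(\Omega(\ell^4)\bigr)^\ell\,\ell^{-3\ell}\le1.$$
This proves the lemma. ∎

### 5.5. From a solution to a colouring

Fix a marking that avoids every $\mathcal B_s$. Let $S$ consist of the roots and the marked nodes with no marked $\Lambda$-neighbour. Then $S$ is independent in $\Lambda$.

For each $s\in S$, choose a working route $R(s)$. If it is open, its end is a non-root member of $S$, which we call the *successor* of $s$. We need two facts.

**(C)** *If $u$ is the successor of $s$, then $R(s)R(u)$ is clean.*

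This holds because $R(s)$ is admissible and $R(u)$ is good.

**(D)** *If $s,u\in S$ are distinct and neither is the successor of the other, then no node of $R(s)$ clashes with a node of $R(u)$.*

Suppose that node $i$ of $R(s)$ clashes with node $j$ of $R(u)$. By symmetry, assume $j\le i$. Then $u$ threatens $R(s)$. It is neither in $\Lambda(s)\cup\{s\}$ nor the successor of $s$, so $u\in F(R(s))$. But $u$ is marked, a contradiction.

Delete the last node from each open route $R(s)$. Call the nodes remaining on the chosen routes *active*. Each deleted node is still active, as the first node of its own route.

By (C), (D) and the cleanness of each route, two occurrences of active nodes can clash only if they are consecutive in some $R(s)$ or $R(s)R(u)$. In particular, each active node occurs exactly once. This gives the following properties.

1. Each long active node has exactly one chosen outgoing step, and it leads to an active node.
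2. Distinct active nodes clash only if a chosen step joins them.
3. No chosen step enters a root. Indeed, a root occurs first on its own route and is not a successor.
4. No three distinct active nodes clash pairwise. By 1 and 2, they would form a directed triangle. But any two consecutive chosen steps lie in a clean walk.

Fire all active nodes simultaneously, firing each long node at the edge of its chosen step. A vertex lies in the territories of at most two active nodes, and any two such nodes are joined by a step. By Lemma 8, the result is proper.

Consider a chosen step $a\to b$ through $f$, with $x$ as in Lemma 8(ii). Then $N[x]\subseteq T(a)\cap T(b)$. By property 4, no other active territory meets $N[x]$. So $f$ is repairable at $x$.

Consider $e\in U$, with root $b=b(e)$ and $x$ as in Lemma 8(i). The set $N[x]$ lies within distance 2 of the start of $b$. By properties 2 and 3, the only other active node that can clash with $b$ is the next node on its route. By usability, the territory of that node avoids $N[x]$. So $e$ is repairable at $x$.

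The sets $N[x]$ belonging to different repairs are disjoint. Indeed, the active territories containing a vertex of $N[x]$ are exactly those of $a$ and $b$, or exactly that of the root $b$, and this identifies the repair.

We can therefore perform all repairs at once. The resulting colouring has domain $\operatorname{dom}(c)\cup U$, and every rule used has radius $O(\ell)$. This proves Proposition 7 and Theorem 3. ∎

## References

* [B1] A. Bernshteyn, A fast distributed algorithm for $(\Delta+1)$-edge-coloring, *J. Combin. Theory Ser. B* 152 (2022).
* [B2] A. Bernshteyn, Distributed algorithms, the Lovász Local Lemma, and descriptive combinatorics, *Invent. Math.* 233 (2023).
* [BBN] Y. Bourreau, S. Brandt, A. Narayanan, Fast distributed $(\Delta+1)$-edge coloring in bipartite graphs, arXiv:2610.22690.
* [BBW] A. Bernshteyn, M. Bowen, F. Weilacher, Measurable matchings in unbalanced graphs, arXiv:2606.11558.
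* [BD1] A. Bernshteyn, A. Dhawan, Borel Vizing's theorem for graphs of subexponential growth, *Proc. Amer. Math. Soc.* (2025).
* [BD2] A. Bernshteyn, A. Dhawan, Fast algorithms for Vizing's theorem on bounded degree graphs, *J. Combin. Theory Ser. B* (2025).
* [BW] A. Bernshteyn, F. Weilacher, Borel versions of the Local Lemma and LOCAL algorithms for graphs of finite asymptotic separation index, *Trans. Amer. Math. Soc.* 378 (2025); arXiv:2308.14941.
* [C] A. B. G. Christiansen, The power of multi-step Vizing chains, STOC 2023.
* [CHLPU] Y.-J. Chang, Q. He, W. Li, S. Pettie, J. Uitto, Distributed edge coloring and a special case of the constructive Lovász Local Lemma, *ACM Trans. Algorithms* 16 (2020).
* [CJMST] C. Conley, S. Jackson, A. Marks, B. Seward, R. Tucker-Drob, Borel asymptotic dimension and hyperfinite equivalence relations, *Duke Math. J.* 172 (2023).
* [CJZ] G. Chen, G. Jing, W. Zang, Proof of the Goldberg–Seymour conjecture on edge-colorings of multigraphs, *J. Comb. Optim.* 50 (2025).
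* [FG] M. Fischer, M. Ghaffari, Sublogarithmic distributed algorithms for Lovász Local Lemma, and the complexity hierarchy, DISC 2017.
* [G] J. Grebík, Measurable Vizing's theorem, arXiv:2303.16440.
* [GP] J. Grebík, O. Pikhurko, Measurable versions of Vizing's theorem, *Adv. Math.* 374 (2020); arXiv:1905.01716.
* [KST] A. Kechris, S. Solecki, S. Todorcevic, Borel chromatic numbers, *Adv. Math.* 141 (1999).
* [L] N. Linial, Locality in distributed graph algorithms, *SIAM J. Comput.* 21 (1992).
* [M] A. Marks, A determinacy approach to Borel combinatorics, *J. Amer. Math. Soc.* 29 (2016).
* [RG] V. Rozhoň, M. Ghaffari, Polylogarithmic-time deterministic network decomposition and distributed derandomization, STOC 2020.
* [S] D. Scheide, Graph edge colouring: Tashkinov trees and Goldberg's conjecture, *J. Combin. Theory Ser. B* 100 (2010).
* [SSTF] M. Stiebitz, D. Scheide, B. Toft, L. Favrholdt, *Graph Edge Coloring*, Wiley, 2012.
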